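\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[title]{appendix}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\sS}{\mathscr S}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sM}{\mathsf M}
\newcommand{\sW}{\mathsf W}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\begin{document}
\title{Dirac and Weyl Points in Two-Phase Dielectric Crystals of Generic Shape}
\author{Claude}
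\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the singularities of the entire band structure of a periodic
medium made of two fixed dielectrics, for a generic shape of the interface.
The results hold at every contrast, for both polarizations in two dimensions
and for the full Maxwell system in three. In a honeycomb structure, every band
crossing at nonzero quasi-momentum is a nondegenerate Dirac point, infinitely
many of them lie at the vertex \(K\), and the crossings at the zone center are
nondegenerate quadratic contacts. In a three-dimensional crystal without point
symmetry, every crossing is a Weyl point. Simple bands are Morse functions, and
the spectral edge conjecture holds for two-phase crystals with no point
symmetry other than inversion. These statements follow from a transversality
theorem for variations of the interface. We prove it by showing that the
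interface values of Bloch waves generically obey no quadratic relation.
\end{abstract}

\section{Introduction}

The response of a photonic crystal is governed to a large extent by the points
where its bands cross or have zero group velocity. Dirac cones of honeycomb
structures are the starting point for topological waveguiding \cite{HR}, Weyl
points play the same role in three dimensions \cite{LFJS}, and the curvature
of a band at a gap edge fixes the effective mass. In practice such a crystal
consists of two given materials. The designer chooses the interface between
them.

Fefferman and Weinstein \cite{FW} proved that honeycomb Schr\"odinger operators
have a Dirac point at the vertex \(K\) of the Brillouin zone, outside a
countable set of couplings; see also \cite{BC,LWZ}. For piecewise constant
media, Cassier and Weinstein \cite{CW} obtained Dirac points in the transverse
electric polarization at high contrast. They assume that the Dirac velocity is
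nonzero, and they ask for a genericity theorem that allows nonsmooth
coefficients. Huang, Li and Liu \cite{HLL}, whose paper is our starting point,
treat the transverse magnetic polarization. They construct one Dirac point at
\(K\) for small inclusions of high contrast and continue it to all sizes
outside a discrete set. These works follow particular eigenvalues at a
particular quasi-momentum. They leave open what happens in the other bands and
in the rest of the Brillouin zone.

The expected answer is classical. Crossings should obey the rule of von Neumann
and Wigner \cite{vNW}, as formulated for crystals by Herring \cite{Herring}.
Gap edges should be simple, isolated and nondegenerate, which is the spectral
edge conjecture \cite[Conjecture~5.25]{Kuchment}. After the partial results in
\cite{CdV,KR,PS,FK}, Tao and Yang \cite{TY} recently proved the edge conjecture
for Schr\"odinger operators with generic bounded potentials. Conical crossings
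are known to be generic for families of matrices \cite{Drouot}, and the
existence and stability of Weyl points are studied in \cite{LW}. A theorem
about generic coefficients, however, says nothing about two-phase media. These
form a very thin subset of all media, and their variations are carried by a
hypersurface.

In this paper we keep both materials fixed and vary only the interface, within
a prescribed symmetry class. The permittivity is \(n=1+\tau\mathbf 1_\Omega\)
with any \(\tau>-1\), \(\tau\ne0\). We treat the transverse magnetic (TM) and
transverse electric (TE) equations in the plane and the Maxwell system in
space. A generic shape is one outside a meagre, Haar-null set of smooth
deformations of an arbitrary initial shape. All statements concern positive
frequencies.

Our first result describes a generic honeycomb in either polarization
(Theorem~\ref{thm:honeycomb}). No eigenvalue has multiplicity above two. Every
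double eigenvalue \(\lambda\) at a quasi-momentum \(k\notin\Lambda^*\) is a
Dirac point:
\begin{equation}\label{eq:cone}
 \lambda_\pm(k+p)=\lambda+v\cdot p\pm|Bp|+O(|p|^2),
 \qquad \det B\ne0 .
\end{equation}
Infinitely many Dirac points lie at \(K\), where the cones are circular. At
\(k=0\) the double eigenvalues split quadratically. Every critical point of a
simple band is nondegenerate.

The second result concerns the Maxwell system (Theorem~\ref{thm:weyl}). For a
generic shape without point symmetry, every crossing is a Weyl point, that is,
it has the form \eqref{eq:cone} with \(p\in\R^3\). With inversion symmetry the
crossings form smooth nodal lines. In both classes the spectral edge conjecture
holds and the positive spectrum is absolutely continuous. The classical theorem
on absolute continuity for Maxwell's equations \cite{Morame} requires smooth
coefficients.

Third, for a generic shape these conclusions survive a change of the contrast
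or of the inclusion size, apart from countably many values of the parameter
(Corollary~\ref{cor:family}). Along such a family a Dirac point at \(K\) can be
lost only by colliding with another eigenvalue. Our results thus cover all
bands and all quasi-momenta, whereas \cite{HLL} covers one branch for each
prescribed shape. They make no claim about a prescribed shape such as a disk.

The proof rests on a transversality theorem. Transversality can fail only if
finitely many Bloch waves and their derivatives in \(k\) satisfy a quadratic
relation on the interface. We show that such relations have infinite
codimension. The use of transversality for eigenvalue problems goes back to
Uhlenbeck \cite{Uhlenbeck}. The idea of differentiating a degeneracy once more,
and of detecting infinite rank with rapidly oscillating boundary variations, is
due to Henry \cite{Henry}. Greilhuber and Kepplinger \cite{GK} proved an
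infinite-codimension theorem of this kind for quadratic relations among
Laplace--Beltrami eigenfunctions, with the metric as the parameter. The main
new difficulty here lies in the vector models. There the relation is only the
trace of a matrix kernel, and cancellations occur in its derivative. We remove
them by extracting further relations from that derivative and differentiating
these in turn.

Section~2 sets up the models and an effective matrix for each Bloch point.
Section~3 shows that the interface controls all Taylor coefficients of this
matrix that the symmetry allows. Section~4 derives the results on band
structure. Appendix~\ref{app:response} computes the response of a wave to a
displacement of the interface.

\section{Model and preliminaries}

\subsection{Geometric setting and dielectric model}

Let \(\Lambda\subset\R^d\), \(d\in\{2,3\}\), be a lattice with cell \(Y\) and
reciprocal lattice \(\Lambda^*\). Let \(\Pi\subset O(d)\) be a finite group
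preserving \(\Lambda\), and put \(G=\Lambda\rtimes\Pi\). Fix a \(G\)-invariant
open set \(\Omega_0\) lying on one side of its smooth nonempty boundary
\(\Sigma_0\). We make no connectedness assumption.

Let \(\cX\) be the Fr\'echet space of smooth, \(\Lambda\)-periodic,
\(\Pi\)-equivariant vector fields. A \emph{shape} is a diffeomorphism
\(\Phi\in\mathrm{id}+\cX\). The shapes form an open set \(\sS\), and each one
defines
\[
 \Omega=\Phi(\Omega_0),\qquad \Sigma=\Phi(\Sigma_0),\qquad
 n=1+\tau\mathbf 1_\Omega .
\]
The \emph{honeycomb class} is the case where \(\Lambda\) is triangular and
\(\Pi\) is generated by the rotation through \(\pi/3\). It contains the smooth
structures of \cite{HLL,CW}, with the origin at the center of a hexagon.

For \(\lambda>0\) we consider the following equations for the electric field:
\begin{align*}
 &\text{(TM)} & -\Delta u&=\lambda nu, & u&:\R^2\to\mathbb C,\\
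 &\text{(TE)} & \curl^*\curl u&=\lambda nu, & u&:\R^2\to\mathbb C^2,\\
 &\text{(3D)} & \curl\curl u&=\lambda nu, & u&:\R^3\to\mathbb C^3.
\end{align*}
We call the last two the \emph{vector models}. In (TE), the substitution
\(H=\curl u\) gives the equivalent equation
\(-\dv(n^{-1}\nabla H)=\lambda H\). Let \(L=\nabla\) in (TM) and \(L=\curl\)
otherwise. The solutions satisfying
\(u(x+\mathbf l)=e^{ik\cdot\mathbf l}u(x)\), \(\mathbf l\in\Lambda\), form the
kernel of
\[
 \fa(u,v)=\int_Y\bigl(\overline{Lu}\cdot Lv-\lambda n\,\overline u\cdot v\bigr)\,dx
\]
on the \(k\)-quasiperiodic space \(H^1\) or \(H(\curl)\). This Hermitian form
is Fredholm; in the vector models one uses \(\lambda>0\) and the compactness
theorem of \cite{Weber80}. If the kernel is nonzero, \((k,\lambda)\) is a
\emph{Bloch point}, and the dimension of the kernel is its multiplicity.

An element \(g\in\Pi\) acts by \(u\mapsto u\circ g^{-1}\) on scalars and by
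\(u\mapsto gu\circ g^{-1}\) on vector fields. Let \(\cC u=\overline u\) and
\(\cC k=-k\). Each \(\gamma\in\widehat\Pi:=\Pi\times\{1,\cC\}\) takes solutions
with quasi-momentum \(k\) to solutions with quasi-momentum \(\gamma k\). We
write
\[
 S=\{\gamma\in\widehat\Pi:\gamma k-k\in\Lambda^*\},\qquad
 \ff=\{p\in\R^d:\gamma p=p\text{ for all }\gamma\in S\}.
\]
An eigenspace at \(k\) is \emph{irreducible} if it has no proper nonzero
\(S\)-invariant complex subspace.

Let \(\nu\) be the unit normal pointing out of \(\Omega\), and put \(n_+=1\),
\(n_-=1+\tau\). A solution is smooth up to \(\Sigma\) from both sides. We
attach to it two traces, which we regard as functions of local coordinates
\(s\) on \(\Sigma_0\). In (TM) they are \(e(u)=u\) and \(b(u)=\partial_\nu u\).
In the vector models they are \(e(u)=(e_T,e_N)\) and \(b(u)=(b_T,0)\), where
\begin{gather*}
 e_{T,j}=u\cdot\partial_{s_j}\Phi,\qquad
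 e_N=\frac{n\,u\cdot\nu}{\sqrt{n_+n_-}},\\
 b_{T,j}=\sum_{l,m}\nu_l\,\partial_{s_j}\Phi_m\,(\partial_lu_m-\partial_mu_l).
\end{gather*}
By the transmission conditions, both traces are the same from the two sides.
Tangential components are always contracted with the metric of \(\Sigma\).

In each phase the components of \(u\) solve a Helmholtz equation with constant
coefficients, and \(\dv u=0\) in the vector models. If \(e(u)=b(u)=0\) on an
open piece of \(\Sigma\), the Cauchy data of these components vanish on both
sides. This gives \emph{unique continuation}: a solution on a connected open
set is zero if it vanishes on an open subset, or if both of its traces vanish
on an open piece of \(\Sigma\).

\subsection{Generic shapes}

\begin{defi}
A set of shapes is \emph{negligible} if it is covered by countably many closed
sets \(\mathcal Z_j\), each having a finite-dimensional subspace
\(E_j\subset\cX\) such that \(\mathcal Z_j\) meets every translate of \(E_j\)
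in a set of Lebesgue measure zero. A property is \emph{generic} if it holds
outside a negligible set.
\end{defi}

Negligible sets are meagre and Haar null. In particular, a generic property can
be achieved by an arbitrarily \(C^\infty\)-small deformation that keeps the
symmetry. A map on a Fr\'echet space is called smooth if all its iterated
directional derivatives exist and are jointly continuous.

\begin{lem}\label{lem:sard}
Let \(F(\Phi,y)\) be smooth on an open subset of \(\sS\times\R^M\).
\begin{enumerate}
\item[(a)] Suppose that \(F\) takes values in a Euclidean space, and let \(Z\)
be a submanifold. For generic \(\Phi\), the map \(F(\Phi,\cdot)\) is transverse
to \(Z\) at every \(y\) where \(d_\Phi F\) is onto.
\item[(b)] Suppose that \(F\) takes values in the smooth functions on an open
set. For generic \(\Phi\), the derivative \(d_\Phi F\) has finite rank at every
\(y\) where \(F(\Phi,y)=0\).
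\end{enumerate}
\end{lem}

\begin{proof}
By the Lindel\"of property it suffices to work near one pair \((\Phi_0,y_0)\)
at which the assertion fails. In (a), compose \(F\) with a submersion defining
\(Z\), so that \(Z=\{0\}\). Choose a finite-dimensional \(E\subset\cX\) on
which \(d_\Phi F\) is onto. This persists near \(\mathcal U\times T\), where
\(\mathcal U\) is a small closed neighborhood of \(\Phi_0\) and \(T\) is a
small compact neighborhood of \(y_0\). Consider the \(\Phi\in\mathcal U\) for
which \(F=0\) and \(d_yF\) is not onto at some \(y\in T\). They form a closed
set, and it is null in each translate of \(E\) by the finite-dimensional
parametric transversality theorem.

In (b), compose \(F\) with \(M+1\) real linear functionals for which the
derivative in \(\Phi\) is onto, and apply (a). A map defined on \(\R^M\) is
transverse to \(0\in\R^{M+1}\) only if it omits \(0\).
\end{proof}

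\subsection{The effective matrix}

We use a Schur-complement reduction whose auxiliary functions are supported
away from the interface. Fix a nonzero \(G\)-invariant smooth function
\(\zeta\ge0\), supported in the \(G\)-orbit of a small closed ball. We choose
the ball so that it misses \(\Sigma_0\) and its images are disjoint. Then
\(O=\R^d\setminus\Phi(\supp\zeta)\) is connected.

\begin{prop}\label{prop:effective}
Let \((k_0,\lambda_0)\) be a Bloch point of \(\Phi_0\), with eigenspace \(\cK\)
and stabilizer \(S\). For \((\Phi,p,\lambda)\) near \((\Phi_0,0,\lambda_0)\)
there is a linear map \(\Psi=\Psi(\Phi,p,\lambda)\) from \(\cK\) into the
\((k_0+p)\)-quasiperiodic functions with the following properties. Here
\(\sM(u,v):=\fa(\Psi u,\Psi v)\).
\begin{enumerate}
\item[(a)] If \(u\ne0\), then \(\Psi u\) is a nonzero solution in \(O\).
\item[(b)] \(\Psi\) maps \(\ker\sM\) onto the eigenspace at
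\((k_0+p,\lambda)\), and \(\sW:=-\partial_\lambda\sM\) is positive definite.
\item[(c)] \(\gamma\Psi(\Phi,p,\lambda)=\Psi(\Phi,\gamma p,\lambda)\gamma\) for
\(\gamma\in S\).
\item[(d)] \(\sM\) is smooth, and analytic in \((p,\lambda)\). Near
\(\Sigma_0\), the pullback of \(\Psi u\) depends smoothly on
\((\Phi,p,\lambda)\) in the \(C^\infty\) topology of either side.
\end{enumerate}
\end{prop}

\begin{proof}
Pull back by \(\Phi\), treating vector fields as one-forms, and remove the
factor \(e^{ip\cdot x}\). Then \(\fa\) becomes a form on the fixed
\(k_0\)-quasiperiodic space \(\mathcal V\), and it depends analytically on
\((D\Phi,p,\lambda)\). We identify \(\cK\) with its pullback and set
\[
 \mathcal V_0=\Bigl\{w\in\mathcal V:
 \int_Y\zeta\,\overline u\cdot w\,dx=0\text{ for all }u\in\cK\Bigr\}.
\]
Unique continuation gives \(\mathcal V=\cK\oplus\mathcal V_0\). At the base
point \(\fa\) is Fredholm with kernel \(\cK\). It is therefore invertible on
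\(\mathcal V_0\), and it remains so nearby. Hence \(u+\mathcal V_0\) contains
exactly one element that is \(\fa\)-orthogonal to \(\mathcal V_0\). Let
\(\Psi u\) be this element, expressed in the original variables.

Test functions supported off \(\supp\zeta\) belong to \(\mathcal V_0\), so
\(\Psi u\) is a solution in \(O\). It is nonzero there at the base point by
unique continuation, and nearby by continuity. Every eigenfunction is
\(\fa\)-orthogonal to \(\mathcal V_0\), and so has the form \(\Psi u\). This
gives the first part of (b). The same orthogonality gives
\(\sW(u,v)=\int_Yn\,\overline{\Psi u}\cdot\Psi v\). Since \(\mathcal V_0\) is
\(S\)-invariant, (c) follows from uniqueness.

Smooth and analytic dependence in \(\mathcal V\) is clear from the
construction. Near \(\Sigma_0\), each parameter derivative solves a
transmission problem with piecewise smooth coefficients, whose data involve
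only lower parameter derivatives. Local regularity for such problems (see
\cite[Chapter~4]{McLean}, and \cite{Weber81} for Maxwell's equations) bounds
these derivatives inductively in all piecewise Sobolev norms, locally uniformly
in the parameters. Interpolation with the \(L^2\) norm proves (d).
\end{proof}

A \emph{chart} consists of such a base point and a small neighborhood of
\((\Phi_0,0,\lambda_0)\) in \(\sS\times\ff\times(0,\infty)\). For
\((\Phi,t,\lambda)\) in a chart, \(k_0+t\) has stabilizer \(S\). We say that
the Bloch point \((k_0+t,\lambda)\) of \(\Phi\) is \emph{centered} in the chart
if \(\sM(\Phi,t,\lambda)=0\). This holds for all nearby Bloch points that have
the same stabilizer and multiplicity as the base point. By the Lindel\"of
property we can fix countably many charts such that every Bloch point of every
shape is centered in one of them.

Let \(J^r\) be the real space of \(S\)-equivariant polynomials of degree at
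most \(r\) from \(\R^d\) to the Hermitian forms on \(\cK\). By (c), the Taylor
polynomial of \(p\mapsto\sM(\Phi,t+p,\lambda)\) defines a smooth map
\[
 j^r\sM(\Phi,t,\lambda)\in J^r .
\]
At a centered point, let \(\sM_1(p)\) and \(\sM_2(p)\) be its linear and
quadratic parts. The ordered eigenvalues of \(\sM\) decrease strictly in
\(\lambda\), so each has exactly one nearby zero. By Weyl's inequality, the
Bloch eigenvalues near \(\lambda\) at \(k_0+t+p\) are
\begin{equation}\label{eq:bands}
 \lambda+\operatorname{spec}\bigl(\sW^{-1/2}\sM_1(p)\sW^{-1/2}\bigr)+O(|p|^2).
\end{equation}
If \(\sM_1=0\), the same formula holds with \(\sM_2\) in place of \(\sM_1\) and
with error \(O(|p|^3)\).

\section{Variation of the interface}

\subsection{First variations}

No open piece of \(\Sigma_0\) lies in a mirror of \(G\), since the reflection
would exchange the two phases. We can therefore fix a small coordinate patch
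\(U\subset\Sigma_0\) whose closure has disjoint images under \(G\). Given
\(h\in C_c^\infty(U)\), extend \(h\nu\) from \(\Phi(U)\) to a field
\(X\in\cX\). We do this linearly in \(h\), with support near the orbit of
\(\Phi(U)\) and away from \(\Phi(\supp\zeta)\). A dot denotes the derivative
along \(\Phi_\varepsilon=(\mathrm{id}+\varepsilon X)\circ\Phi\) at
\(\varepsilon=0\), with \(p\) and \(\lambda\) fixed.

The first lemma is a form of the perturbation formula of \cite{Johnson}.

\begin{lem}\label{lem:hadamard}
In all three models,
\[
 \dot\sM(u,v)=-\lambda\tau\int_{\Sigma/\Lambda}(X\cdot\nu)\,
 \overline{e(\Psi u)}\cdot e(\Psi v)\,dS .
\]
\end{lem}

\begin{proof}
The shapes \(\Phi_\varepsilon\) and \(\Phi\) agree near \(\supp\zeta\), so they
impose the same constraints in the original variables. Orthogonality gives
\(\sM_\varepsilon(u,v)=\fa_\varepsilon(\Psi u,\Psi_\varepsilon v)\) and
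\(\sM(u,v)=\fa(\Psi u,\Psi_\varepsilon v)\). Hence
\[
 \sM_\varepsilon(u,v)-\sM(u,v)
 =-\lambda\int_Y(n_\varepsilon-n)\,\overline{\Psi u}\cdot\Psi_\varepsilon v\,dx .
\]
In the layer between the two interfaces, one factor is evaluated in the outer
phase and the other in the inner phase. For either assignment, the product of
the one-sided limits is \(\overline{e(\Psi u)}\cdot e(\Psi v)\).
\end{proof}

For linear maps \(\mathcal T_1,\mathcal T_2\) from \(C_c^\infty(U)\) to smooth
functions on \(U\), we write \(\mathcal T_1h\equiv\mathcal T_2h\) if the
following holds. For any compact \(C,C'\subset U\) there is \(j_0\) such that
\begin{equation}\label{eq:smoothing}
 \|(\mathcal T_1-\mathcal T_2)h\|_{C^j(C')}\le c_j\|h\|_{C^{j_0}}
 \qquad\text{for all }j,\text{ if }\supp h\subset C .
\end{equation}

\begin{prop}\label{prop:response}
For each \(\Phi\) and \(\lambda>0\) there is a properly supported classical
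pseudodifferential operator \(\cA\) on \(U\) with the following property. Let
\(v\) be a solution near \(\Phi(U)\) that depends smoothly on the shape, in the
sense of Proposition~\ref{prop:effective}(d). Then
\begin{equation}\label{eq:response}
 \dot e(v)\equiv\cA\bigl(h\,e(v)\bigr)+h\,b(v).
\end{equation}
In coordinates that are orthonormal at the point considered, the principal
symbol of \(\cA\) is \(a(\xi)=\lambda\tau/(2|\xi|)\) in (TM). In the vector
models it is
\begin{equation}\label{eq:symbol}
 a(\xi)=\begin{pmatrix}
 \kappa\,\xi\xi^T/|\xi|&i\beta\xi\\
 -i\beta\xi^T&-\kappa|\xi|
 \end{pmatrix},\qquad
 \kappa=\frac{n_+-n_-}{n_++n_-},\quad
 \beta=\frac{2\sqrt{n_+n_-}}{n_++n_-}.
\end{equation}
\end{prop}

The proof is in Appendix~\ref{app:response}. Note that \(\kappa\ne0\) and
\(\beta\ne0\).

\begin{lem}\label{lem:rank}
Suppose that \(\mathcal Th\equiv\mathcal Ph\), where \(\mathcal P\) is a
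classical pseudodifferential operator and \(\mathcal T\) is continuous and of
finite rank. Then every homogeneous term in the symbol of \(\mathcal P\)
vanishes.
\end{lem}

\begin{proof}
Restrict the range of \(\mathcal T\) to a closed ball. All \(C^j\) norms are
equivalent on this finite-dimensional space, so \(\mathcal Th\equiv0\) and
\(\mathcal Ph\equiv0\). Suppose that the first nonzero term of the symbol has
degree \(\mu\) and does not vanish at \((s_0,\xi_0)\). Take
\(h=\phi\,e^{i\omega s\cdot\xi_0}\) with \(\phi=1\) near \(s_0\). As
\(\omega\to\infty\), the \(C^j\) norm of \(\mathcal Ph\) near \(s_0\) is at
least \(c\,\omega^{\mu+j}\), whereas \(\|h\|_{C^{j_0}}=O(\omega^{j_0})\). This
contradicts \eqref{eq:smoothing} for large \(j\).
\end{proof}

\subsection{Absence of quadratic relations}

\begin{thm}\label{thm:onto}
Fix a chart and \(r\ge0\). For generic \(\Phi\), the derivative
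\(d_\Phi j^r\sM:\cX\to J^r\) is onto at every point \((\Phi,t,\lambda)\) of the
chart.
\end{thm}

\begin{proof}
\textit{Step 1: encode a failure by a two-point kernel.}
Let \(c\) be a linear functional on \(J^r\). Extend it by averaging over \(S\)
to all polynomials with values in Hermitian forms, and then complex linearly to
polynomials with values in sesquilinear forms. In a basis \((u_j)\) of \(\cK\)
it reads
\(c(j^r\sM)=\sum c^\alpha_{jl}\,\partial_p^\alpha\sM(u_j,u_l)\).
On \(O\times O\), define
\[
 \rho(x,y)=\sum_{|\alpha|\le r}\sum_{j,l}c^\alpha_{jl}\,
 \partial_p^\alpha\bigl[\overline{\Psi u_j(x)}\;\Psi u_l(y)^T\bigr]_{p=t},
 \qquad Q=\sum_{\gamma\in\widehat\Pi}\gamma\rho ,
\]
where \(\gamma\) acts on both factors. Since \(c\) is real on Hermitian forms,
\(\rho(x,y)^T=\overline{\rho(y,x)}\). Thus \(Q\) is real and
\(Q(x,y)^T=Q(y,x)\). The invariance of \(c\) and
Proposition~\ref{prop:effective}(c) give \(\gamma\rho=\rho\) for
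\(\gamma\in S\).

List the functions \(\gamma\,\partial_p^\alpha\Psi u_j\), with
\(\gamma\in\widehat\Pi\) and \(|\alpha|\le r\), as \(v_1,\dots,v_M\). They are
solutions in \(O\) with the same \(\lambda\), and they depend smoothly on
\((\Phi,t,\lambda)\). We have \(Q=\sum Q_{jl}\,v_j(x)v_l(y)^T\), with
coefficients depending only on \(c\). On \(U\times U\), put
\[
 q(s,s')=\sum Q_{jl}\,e(v_j)(s)\,e(v_l)(s')^T,\qquad
 w(s,s')=\sum Q_{jl}\,b(v_j)(s)\,e(v_l)(s')^T .
\]
Then \(q\) is real and \(q(s,s')^T=q(s',s)\). Lemma~\ref{lem:hadamard} gives
\[
 c(j^r\dot\sM)=-\frac{\lambda\tau}{2}\int_Uh(s)\,\tr q(s,s)\,dS .
\]
If \(d_\Phi j^r\sM\) is not onto, there is therefore \(c\ne0\) such that
\begin{equation}\label{eq:relation}
 \tr q(s,s)=0\qquad\text{for all }s\in U .
\end{equation}

\step{Step 2: show that \(Q\ne0\).}
Put \(k=k_0+t\). As a function of \(\mathbf l\in\Lambda\), the kernel
\((\gamma\rho)(x,y+\mathbf l)\) is \(e^{i\gamma k\cdot\mathbf l}\) times a
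polynomial. Exponential polynomials with distinct characters are linearly
independent, and the part of \(Q\) with character \(e^{ik\cdot\mathbf l}\) is
\(|S|\rho\). So \(Q=0\) would imply \(\rho=0\). Let \(r'\) be the largest
\(|\alpha|\) with \(c^\alpha\ne0\). The terms of degree \(r'\) in
\(e^{-ik\cdot\mathbf l}\rho(x,y+\mathbf l)\) are
\[
 \sum_{|\alpha|=r'}(i\mathbf l)^\alpha\sum_{j,l}c^\alpha_{jl}\,
 \overline{\Psi u_j(x)}\;\Psi u_l(y)^T .
\]
They do not vanish identically, because the \(\Psi u_j\) are linearly
independent on \(O\). Hence \(Q\ne0\).

\step{Step 3: discard a negligible set.}
Write \(R_\alpha(s)=\partial_s^\alpha q(s,s')|_{s'=s}\). Consider the following
countably many functions of \(\Phi\) and of the finite-dimensional parameters
\(t\), \(\lambda\), \(c\) and \(\theta\in\mathbb C^M\):
\begin{itemize}
\item \(\tr q(s,s)\) and each entry of each \(R_\alpha\), as functions on
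\(U\);
\item \(e(\sum\theta_jv_j)\) restricted to \(U'\), where \(U'\) runs through a
countable base of open subsets of \(U\).
\end{itemize}
By Lemma~\ref{lem:sard}(b), a generic \(\Phi\) has the following property:
\begin{equation}\label{eq:star}
 \begin{gathered}
 \text{if one of these functions vanishes identically,}\\
 \text{then its derivative in \(\Phi\) has finite rank.}
 \end{gathered}
\end{equation}
Fix such a \(\Phi\), and suppose that \eqref{eq:relation} holds with
\(c\ne0\). We shall reach a contradiction.

\step{Step 4: show that \(q\) vanishes to finite order on the diagonal.}
Let \(v\) belong to the span of the \(v_j\), and suppose that \(e(v)=0\) on
some \(U'\). On \(U'\), formula \eqref{eq:response} reduces to
\(\dot e(v)\equiv h\,b(v)\). By \eqref{eq:star} and Lemma~\ref{lem:rank},
\(b(v)=0\) on \(U'\). Unique continuation then gives \(v=0\). So \(v\mapsto
e(v)|_{U'}\) is injective on this span, for every \(U'\).

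Choose a basis \(f_1,\dots,f_m\) of the span, and write
\(Q=\sum Q'_{jl}f_jf_l^T\). Each component of \(e\) gives a
\(\mathbb C^m\)-valued function \((e(f_j))_j\). Let
\(E(s)\subset\mathbb C^m\) be spanned by all derivatives of these functions at
\(s\), including those of order zero. On a connected open set where
\(\dim E(s)\) is maximal, \(E\) is a smooth bundle that is closed under
differentiation. It is therefore constant there, and injectivity forces
\(E=\mathbb C^m\). If all \(R_\alpha\) vanished, we would get
\(\sum_lQ'_{jl}\,e(f_l)=0\) on this set for every \(j\). Injectivity would then
give \(Q=0\), contrary to Step~2.

Let \(\ell\) be the least \(|\alpha|\) for which \(R_\alpha\) does not vanish
identically on \(U\). Then
\[
 q(s+z,s)=P_s(z)+O(|z|^{\ell+1}),
\]
where \(P=P_s\) is a homogeneous polynomial of degree \(\ell\), and
\(P_s\ne0\) for some \(s\). The symmetry of \(q\) implies
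\begin{equation}\label{eq:parity}
 P^T=(-1)^\ell P .
\end{equation}

\step{Step 5: differentiate the relations.}
By \eqref{eq:response}, up to remainders satisfying \eqref{eq:smoothing},
\begin{align*}
 \dot q(s,s')={}&\sum Q_{jl}\Bigl[\cA\bigl(he(v_j)\bigr)(s)\,e(v_l)(s')^T
 +e(v_j)(s)\,\cA\bigl(he(v_l)\bigr)(s')^T\Bigr]\\
 &+h(s)\,w(s,s')+h(s')\,w(s',s)^T .
\end{align*}
Let \(|\alpha|\le\ell\). Applying \(\partial_s^\alpha\) and setting \(s'=s\),
we obtain \(\dot R_\alpha\equiv\mathcal P_\alpha h+\mathcal D_\alpha h\). Here
\(\mathcal D_\alpha\) is the differential operator that comes from the second
line. The pseudodifferential operator \(\mathcal P_\alpha\) has order at most
\(\operatorname{ord}\cA+|\alpha|-\ell\), and its symbol of that degree is
\begin{equation}\label{eq:sigma}
 (\sigma_\alpha)_{jl}=\sum_m\Bigl\{P_{ml}(D_\xi)\bigl[(i\xi)^\alpha a_{jm}\bigr]
 +(\partial^\alpha P_{jm})(-D_\xi)\,a_{lm}\Bigr\},
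 \qquad D_\xi=-i\partial_\xi .
\end{equation}
Indeed, if \(f(s+z,s)\) has leading homogeneous term \(f_0(z)\), and
\(\mathcal B\) has principal symbol \(\mathsf b\), then
\(h\mapsto\mathcal B(f(\cdot,s)h)(s)\) has leading symbol
\(f_0(D_\xi)\mathsf b\). By \eqref{eq:star} and Lemma~\ref{lem:rank},
\begin{equation}\label{eq:rule}
 \begin{gathered}
 \text{if an entry of \(R_\alpha\) vanishes on \(U\), then the same entry}\\
 \text{of \(\sigma_\alpha\) is a polynomial in \(\xi\ne0\), for each \(s\in U\).}
 \end{gathered}
\end{equation}
When we compute a symbol at a point \(s\), we make a linear change of
coordinates so that they are orthonormal there.

In (TM), relation \eqref{eq:relation} says that \(R_0=0\), and \(\ell\) is even
by \eqref{eq:parity}. Where \(P_s\ne0\), the symbol \(\sigma_0=2P(D_\xi)a\) is
a nonzero multiple of \(|\xi|^{-1-\ell}\). This contradicts \eqref{eq:rule} and
finishes the proof for (TM).

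\step{Step 6: show that \(\ell\ge1\) in the vector models.}
The variation of the metric of \(\Sigma\) is of order zero in \(h\), and so is
\(\mathcal D_0\). The derivative of \(\tr q(s,s)\) therefore has the
first-order symbol
\[
 2\tr\bigl(a(\xi)R_0\bigr)
 =2\kappa\Bigl(\frac{\xi^T(R_0)_{TT}\,\xi}{|\xi|}-|\xi|\,(R_0)_{NN}\Bigr).
\]
The off-diagonal blocks drop out because \(R_0\) is symmetric. This symbol
vanishes by \eqref{eq:relation}, \eqref{eq:star} and Lemma~\ref{lem:rank}. So
\((R_0)_{TT}=(R_0)_{NN}I\). Since \(\tr R_0=0\), both blocks vanish on \(U\).

We may now apply \eqref{eq:star} to \((R_0)_{NN}\). Its derivative has the
first-order symbol \(-2i\beta\,\xi\cdot(R_0)_{TN}\). Hence \((R_0)_{TN}=0\) as
well, and \(\ell\ge1\).

\step{Step 7: conclude in three dimensions.}
Here \(z,\xi\in\R^2\), and \(|\xi|^{-1}\) is the Fourier transform of
\((2\pi|z|)^{-1}\). Away from \(z=0\), the inverse transform of
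\eqref{eq:symbol} is therefore the invertible symmetric matrix
\[
 \Gamma(z)=\frac{\kappa}{2\pi|z|^3}\bigl(I_3-3\hat z\hat z^T\bigr),
 \qquad \hat z=(z/|z|,0).
\]
Likewise, the inverse transform of \(\sigma_\alpha\) away from \(z=0\) is
\[
 \Gamma_\alpha=(-1)^\ell(\partial^\alpha\Gamma)P+(\partial^\alpha P)\Gamma .
\]
If an entry of \(\sigma_\alpha\) is a polynomial for \(\xi\ne0\), the
corresponding entry of \(\Gamma_\alpha\) is a polynomial for \(z\ne0\). That
entry is also \(|z|\) times a rational function, so it is zero. By
\eqref{eq:rule}, each entry of \(R_\alpha\) that vanishes on \(U\) thus gives a
vanishing entry of \(\Gamma_\alpha\). Taking \(\alpha=0\), we obtain
\begin{equation}\label{eq:commute}
 (-1)^\ell\,\Gamma P+P\Gamma=0 .
\end{equation}

Suppose that \(\ell\ge2\). Then \(\Gamma_\alpha=0\) also for \(|\alpha|=1\),
and Euler's identity gives \(-3(-1)^\ell\Gamma P+\ell P\Gamma=0\). With
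\eqref{eq:commute}, this yields \((\ell+3)P\Gamma=0\). So \(P_s=0\) for all
\(s\), which is a contradiction.

Suppose that \(\ell=1\). Then \(P(z)\) is antisymmetric and commutes with
\(\Gamma(z)\). It preserves the eigenline spanned by \(\hat z\), and so
\(P(z)\hat z=0\). It follows that
\[
 P_{TT}=0,\qquad P_{NN}=0,\qquad P_{TN}(z)=g(s)\,z^\perp
\]
for a scalar \(g(s)\), where \(z^\perp=(-z_2,z_1)\). In particular
\(z\cdot P_{TN}(z)=0\), a condition that is invariant under linear changes of
coordinates. Hence the entry \(\partial_{s_1}q_{1N}(s,s')|_{s'=s}\) vanishes on
\(U\), and we may use \eqref{eq:rule} once more. Let \(\omega\ne0\) represent
\(\partial_{s_1}\) in the orthonormal coordinates. The corresponding entry of
\(\Gamma_\alpha\) is
\begin{align*}
 0&=-g\,\omega^T(\partial_\omega\Gamma_{TT})z^\perp
 +g\,(\omega\cdot\omega^\perp)\,\Gamma_{NN}\\
 &=\frac{3\kappa g}{\pi|z|^5}\,(\omega\cdot z)(\omega\cdot z^\perp).
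\end{align*}
Thus \(g=0\), and again \(P_s=0\) for all \(s\).

\step{Step 8: conclude for (TE).}
Now \(z,\xi\in\R\) and \(P(z)=Cz^\ell\), where \(C=C(s)\) is a \(2\times2\)
matrix. The symbol \(a\) is linear on each half-line, so \eqref{eq:sigma} gives
\[
 \sigma_{\ell-1}=-i\,\ell!\,\xi^{-1}\bigl(aC-Ca^T\bigr),\qquad
 \sigma_\ell=\ell!\,\bigl((\ell+1)\,aC+Ca^T\bigr).
\]
Since \(R_{\ell-1}=0\), the coefficient of \(\operatorname{sgn}\xi\) in
\(\sigma_{\ell-1}\) vanishes. This means that \(C\) commutes with
\(\operatorname{diag}(1,-1)\), so \(C\) is diagonal. By \eqref{eq:parity},
\(\ell\) is even, and hence \(\ell\ge2\). The two off-diagonal entries of
\(R_\ell\) vanish on \(U\), and
\begin{align*}
 (\sigma_\ell)_{TN}&=i\beta\,\ell!\,\xi\,\bigl((\ell+1)C_{NN}-C_{TT}\bigr),\\
 (\sigma_\ell)_{NT}&=i\beta\,\ell!\,\xi\,\bigl(C_{NN}-(\ell+1)C_{TT}\bigr).
\end{align*}
These are polynomials, so we must also examine \(\mathcal D_\ell\).

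The last row of \(w\) is zero. Thus \((\mathcal D_\ell)_{NT}\) has order zero,
and Lemma~\ref{lem:rank} gives \((\sigma_\ell)_{NT}=0\). The other entry is
\[
 (\mathcal D_\ell)_{TN}h=\partial_s^\ell\bigl(h(s)\,w_{TN}(s,s')\bigr)\big|_{s'=s}.
\]
Put \(\delta=|\partial_s\Phi|\). For a solution \(v\) with \(H=\curl v\), we
have \(b_T(v)=\pm\delta H\). The equation also shows that \(\partial_sH\) is a
fixed constant times \(\delta\,e_N(v)\). Therefore
\(w_{TN}(s,s')=\delta(s)\widetilde w(s,s')\), where
\(\partial_s\widetilde w\) is a multiple of \(q_{NN}\) and so is
\(O(|s-s'|^\ell)\). It follows that
\[
 (\mathcal D_\ell)_{TN}h=\widetilde w(s,s)\,\partial_s^\ell(\delta h).
\]
Since \(\ell\ge2\) and \(\mathcal P_\ell\) has order at most one,
Lemma~\ref{lem:rank} gives first \(\widetilde w(s,s)=0\) on \(U\), and then
\((\sigma_\ell)_{TN}=0\). The two equations for \(C_{TT}\) and \(C_{NN}\) force
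\(C=0\) for all \(s\). This contradiction completes the proof.
\end{proof}

\section{The band structure for generic shapes}

\subsection{Transversality and critical points}

Theorem~\ref{thm:onto} and Lemma~\ref{lem:sard}(a) immediately give the
following result.

\begin{thm}[Transversality]\label{thm:transversality}
Fix a chart, \(r\ge0\), and a submanifold \(Z\subset J^r\). For generic
\(\Phi\), the map \((t,\lambda)\mapsto j^r\sM(\Phi,t,\lambda)\) is transverse
to \(Z\).
\end{thm}

A semialgebraic set is a finite union of analytic submanifolds. So for generic
\(\Phi\), the map \(j^r\sM\) omits any given semialgebraic set of codimension
greater than \(1+\dim\ff\). We shall use finitely many such sets in each of our
countably many charts. The resulting statements then hold at all Bloch points
simultaneously.

\begin{thm}\label{thm:general}
Fix any of the three models, any \(G\) and \(\Omega_0\), and any \(\tau>-1\)
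with \(\tau\ne0\). For a generic shape the following hold.
\begin{enumerate}
\item[(a)] At every Bloch point, the forms \(\sW\) and \(\sM_1(p)\),
\(p\in\ff\), span the space \(J^0\) of \(S\)-invariant Hermitian forms. In
particular, the eigenspace is irreducible if \(\ff=\{0\}\).
\item[(b)] At every simple Bloch point where the gradient of the band vanishes,
its Hessian is invertible.
\item[(c)] At every Bloch point whose eigenvalue is an endpoint of a spectral
gap, the eigenspace is irreducible.
\end{enumerate}
\end{thm}

\begin{proof}
Work in a chart where the point is centered. Transversality to
\(\{0\}\subset J^0\) is the first claim of (a). A reducible eigenspace carries
at least two independent invariant Hermitian forms, which gives the second.

For a simple point, \(J^2\) consists of the \(S\)-invariant real polynomials of
degree at most two. Their constant and linear terms account for \(1+\dim\ff\)
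dimensions. The invariant quadratic form \(|p|^2\) is nondegenerate, so the
degenerate invariant forms make up a proper algebraic subset. The jets of
degenerate critical points therefore have codimension at least \(2+\dim\ff\),
and they are omitted. By \eqref{eq:bands} and the sentence after it, this
proves (b).

At a gap edge, all nearby eigenvalues lie on one side of \(\lambda\). By
\eqref{eq:bands}, \(\sM_1(p)\) is semidefinite, with the same sign for all
\(p\). Hence \(\sM_1=0\) and \(j^1\sM=0\). Transversality to
\(\{0\}\subset J^1\) then requires \(\dim J^1\le1+\dim\ff\). On the other hand,
\(J^1\) contains \(J^0\) and the polynomials \((v\cdot p)\sW\) with
\(v\in\ff\). So \(\dim J^0=1\), which proves (c).
\end{proof}

We record what (a) means at quasi-momenta without special symmetry. If
\(-I\in\Pi\), put \(\iota=(-I)\cC\). This antiunitary involution fixes every
quasi-momentum. Let \(m\) be the multiplicity.
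\begin{itemize}
\item If \(S=\{1\}\), then \(J^0\) consists of all Hermitian matrices, and
\(m^2\le d+1\).
\item If \(S=\{1,\iota\}\), then \(J^0\) consists of the real symmetric
matrices in a basis fixed by \(\iota\), and \(m(m+1)/2\le d+1\).
\end{itemize}
In both cases \(m\le2\). If \(m=2\), the traceless parts of
\(\sW^{-1/2}\sM_1(p)\sW^{-1/2}\) fill the space of traceless Hermitian, or real
symmetric, \(2\times2\) matrices. Thus \eqref{eq:bands} becomes
\begin{equation}\label{eq:rank}
 \lambda_\pm(k+p)=\lambda+v\cdot p\pm|Bp|+O(|p|^2),\qquad
 \operatorname{rank}B=
 \begin{cases}3,&S=\{1\},\\2,&S=\{1,\iota\}.\end{cases}
\end{equation}

The remaining case that we need is \(2k\in\Lambda^*\), with \(S=\{1,\cC\}\) or
\(S=\{1,-I,\cC,\iota\}\). Here \(\ff=\{0\}\). The eigenspace has a basis of
real functions, which in the second case can be taken even or odd. Since the
eigenspace is irreducible, the eigenvalue is simple.

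\subsection{Dirac points in honeycomb structures}

A double Bloch point satisfying \eqref{eq:cone} is called a \emph{Dirac point}
if \(d=2\), and a \emph{Weyl point} if \(d=3\).

\begin{thm}\label{thm:honeycomb}
Consider (TM) or (TE) in the honeycomb class, with any \(\Omega_0\) and any
\(\tau>-1\), \(\tau\ne0\). For a generic shape, every multiple Bloch point is
double and is isolated among the multiple points. Moreover:
\begin{enumerate}
\item[(a)] Every double point with \(k\notin\Lambda^*\) is a Dirac point. There
is none at the midpoints of the edges of the Brillouin zone.
\item[(b)] There are infinitely many Dirac points at \(K\), and each satisfies
\[
 \lambda_\pm(K+p)=\lambda\pm v_D|p|+O(|p|^2),\qquad v_D>0 .
\]
\item[(c)] Every double point at \(k=0\) satisfies
\[
 \lambda_\pm(p)=\lambda+\mu_\pm|p|^2+O(|p|^3),\qquad
 \mu_-<\mu_+,\quad \mu_-\mu_+\ne0 .
\]
\item[(d)] Away from the double points, all bands are Morse functions.
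\end{enumerate}
\end{thm}

\begin{proof}
We have \(S=\{1,\iota\}\) except at \(0\), at \(\pm K\), and at the three edge
midpoints. The preceding discussion covers these midpoints and all points with
\(S=\{1,\iota\}\). Part (d) is Theorem~\ref{thm:general}(b). At \(0\) and
\(\pm K\) we have \(\ff=\{0\}\), so the eigenspaces are irreducible.

At \(\pm K\), the group \(S\) is generated by \(\iota\) and the rotation \(R\)
through \(2\pi/3\), and these commute. An irreducible space is either a line on
which \(R=I\), or has a basis \(u,\iota u\) with \(Ru=e^{2\pi i/3}u\). In this
basis \(\sW\) is scalar. As in \cite{FW}, the equivariant linear polynomials
are exactly
\[
 \begin{pmatrix}0&\vartheta\,(p_1\pm ip_2)\\
 \overline\vartheta\,(p_1\mp ip_2)&0\end{pmatrix},
 \qquad\vartheta\in\mathbb C,
\]
where the sign is determined by the representation. So \(\dim J^1=3\), and
\(j^1\sM\) omits \(0\). At a centered point this says that \(\vartheta\ne0\),
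and \eqref{eq:bands} gives the cone in (b). In the scalar formulation of either
polarization, the operator at \(K\) has compact resolvent, and the sector
\(R=e^{2\pi i/3}\) is infinite-dimensional. This sector therefore contains
infinitely many distinct positive eigenvalues, and each is a Dirac point.

At \(k=0\), an irreducible space is a line or has a basis \(u,\overline u\),
where \(u\) is an eigenvector of the rotation through \(\pi/3\) with nonreal
eigenvalue. In the second case \(\sW\) is scalar, and so is the action of
\(-I\). Hence \(\sM\) is even in \(p\). The equivariant quadratic polynomials
are exactly
\[
 \begin{pmatrix}\vartheta_0|p|^2&\vartheta\,(p_1\pm ip_2)^2\\
 \overline\vartheta\,(p_1\mp ip_2)^2&\vartheta_0|p|^2\end{pmatrix},
 \qquad\vartheta_0\in\R,\quad\vartheta\in\mathbb C .
\]
The jets with zero constant term and with \(\vartheta=0\) or
\(\vartheta_0^2=|\vartheta|^2\) have codimension at least two. They are
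omitted, which gives (c) with \(\mu_\pm=(\vartheta_0\pm|\vartheta|)/\sW\).

Each of these expansions shows that the double point is isolated.
\end{proof}

\subsection{Weyl points and gap edges}

\begin{thm}\label{thm:weyl}
Let \(\Pi=\{I\}\) or \(\Pi=\{\pm I\}\), with any \(\Lambda\), any \(\Omega_0\),
and any \(\tau>-1\), \(\tau\ne0\). For a generic shape the following hold.
\begin{enumerate}
\item[(a)] For the Maxwell system with \(\Pi=\{I\}\), every multiple Bloch
point is a Weyl point.
\item[(b)] For the Maxwell system with \(\Pi=\{\pm I\}\), the multiple points
are double and form smooth curves, across which the bands split linearly.
\item[(c)] For (TM) and (TE), there is no multiple point if \(\Pi=\{I\}\), and
every multiple point is a Dirac point if \(\Pi=\{\pm I\}\).
\item[(d)] In all three models, every positive endpoint of a spectral gap is
attained by a single band, at finitely many quasi-momenta, with a definite
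Hessian at each of them.
\item[(e)] The spectrum in \((0,\infty)\) is absolutely continuous.
\end{enumerate}
\end{thm}

\begin{proof}
We have seen that all eigenvalues with \(2k\in\Lambda^*\) are simple. At other
quasi-momenta, \(S=\{1\}\) or \(S=\{1,\iota\}\). Parts (a)--(c) therefore
follow from the bounds on \(m\) and from \eqref{eq:rank}. The curves in (b) are
the zero sets of the submersions \((t,\lambda)\mapsto\sM\) from \(\R^4\) to the
real symmetric \(2\times2\) matrices.

For all these groups \(S\), irreducible spaces are lines. By
Theorem~\ref{thm:general}(b) and (c), a gap edge is attained only at simple
nondegenerate extrema. They are isolated and form a compact set, so there are
finitely many. This proves (d).

Finally, the multiple points and the critical points project to a null set of
quasi-momenta. Elsewhere the bands are analytic with nonzero gradient. The
preimage of a null subset of \((0,\infty)\) under each band is thus null, and
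(e) follows from the Floquet--Bloch decomposition.
\end{proof}

\subsection{Dependence on the size and the contrast}

Fix \(V\in\cX\) and an open interval \(\mathcal I\) on which
\(\mathrm{id}+\sigma V\) is a diffeomorphism. Let
\(\tau:\mathcal I\to(-1,\infty)\setminus\{0\}\) be real analytic. The choice
\(V=0\) varies only the contrast. Alternatively, as in
\cite[Section~4.1]{HLL}, take \(V(x)=x-z\) near each inclusion with center
\(z\). For \(\Phi\) near the identity and small \(\sigma\), this varies the
size of the inclusions.

\begin{coro}\label{cor:family}
For generic \(\Phi\), the crystal with shape \((\mathrm{id}+\sigma V)\circ\Phi\)
and contrast \(\tau(\sigma)\) satisfies the conclusions of
Theorems~\ref{thm:general}, \ref{thm:honeycomb} and~\ref{thm:weyl}, in their
respective classes, for all but countably many \(\sigma\in\mathcal I\). In the
honeycomb class, for every \(\sigma\in\mathcal I\), each double eigenvalue at
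\(K\) with irreducible eigenspace is a Dirac point.
\end{coro}

\begin{proof}
Add \(\sigma\) to the finite-dimensional parameters of the charts. For fixed
\(\sigma\), variations of \(\Phi\) still produce all the normal displacements
used in Section~3, and Lemma~\ref{lem:sard} allows any finite number of
parameters. The proof of Theorem~\ref{thm:transversality} therefore applies.
For generic \(\Phi\), the analytic map \((\sigma,t,\lambda)\mapsto j^r\sM\) is
transverse to each of the analytic submanifolds \(Z\) used above.

The preimage of \(Z\) is an analytic manifold. Transversality at fixed
\(\sigma\) fails only if \(\sigma\) is a critical value of the projection from
this manifold to \(\mathcal I\). A real-analytic function has at most countably
many critical values \cite{Soucek}, and this proves the first claim. For the
second, \(\dim J^1=3\) at such an eigenvalue, whereas there are only two
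parameters \((\sigma,\lambda)\). So \(j^1\sM\) still omits \(0\).
\end{proof}

\section{Conclusion}

A deformation of the interface between two fixed dielectrics generically
controls every Taylor coefficient of the effective matrix that the symmetry
permits. The band structure of a generic two-phase crystal therefore has the
singularities that a dimension count predicts. For honeycombs these are Dirac
cones, quadratic contacts at the zone center, and nondegenerate critical
points. For the Maxwell system without point symmetry they are Weyl points and
nondegenerate critical points. No asymptotic regime is needed. The method does
not decide whether a prescribed shape is generic, and in three dimensions it
classifies the crossings without asserting that any occur.

\begin{appendices}
\section{The response of the traces}\label{app:response}

We prove Proposition~\ref{prop:response}. Let \(v_\varepsilon\) be the solution
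for the shape \(\Phi_\varepsilon\). On the two sides of \(\Sigma\), put
\(v'_\pm=\partial_\varepsilon v_\varepsilon|_{\varepsilon=0}\), with the
derivative taken at a fixed point of space. These functions are smooth up to
\(\Sigma\) and depend continuously on \(h\). Their Cartesian components satisfy
\((\Delta+\lambda n_\pm)v'_\pm=0\), and \(\dv v'_\pm=0\) in the vector models.
Brackets \([\,\cdot\,]\) denote the outer value minus the inner value.

We use the local Dirichlet-to-Neumann relation for the Helmholtz equation.
There are properly supported scalar classical operators \(\mathcal N_\pm\),
with principal symbol \(|\xi|\), such that
\begin{equation}\label{eq:dtn}
 \partial_\nu v'_\pm\equiv\mp\mathcal N_\pm v'_\pm\qquad\text{on }U .
\end{equation}
This follows from Green's representation formula, because the single-layer
operator is elliptic with principal symbol \(1/(2|\xi|)\) and the double-layer
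operator has order at most \(-1\) \cite[Chapter~7, \S11]{Taylor}. On compact
sets, every \(C^j\) norm of the remainder is bounded by the \(C^1\) norm of
\(v'_\pm\), and hence by one fixed norm of \(h\).

\step{The scalar model.}
We have \(\dot e=v'_\pm+h\,\partial_\nu v\). Differentiate the continuity of
\(v_\varepsilon\) and \(\nabla v_\varepsilon\) across the moving interface.
Since \([\partial_\nu^2v]=-\lambda[n]v\), we get
\[
 [v']=0,\qquad[\partial_\nu v']=\lambda[n]hv=-\lambda\tau hv .
\]
By \eqref{eq:dtn}, \((\mathcal N_++\mathcal N_-)v'\equiv\lambda\tau hv\). We
take \(\cA\) to be \(\lambda\tau\) times a parametrix of
\(\mathcal N_++\mathcal N_-\).

\step{The vector models.}
Let \(v_T\) be the tangential part of \(v\), and put \(D=n\,v\cdot\nu\) and
\(\mathcal H=\dv_\Sigma\nu\). Cartan's formula for the Lie derivative of a
one-form gives, on either side,
\begin{equation}\label{eq:dotT}
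 \dot e_T=v'_{\pm,T}+n_\pm^{-1}\nabla_\Sigma(hD)+h\,b_T(v).
\end{equation}
The normal varies by \(-\nabla_\Sigma h\), and \(\dv v=0\) on each side. Hence
\begin{equation}\label{eq:dotN}
 \dot D=n_\pm\bigl(v'_\pm\cdot\nu-\dv_\Sigma(hv_T)\bigr)-\mathcal HhD .
\end{equation}
The left-hand sides do not depend on the side. This gives two jump conditions,
\begin{equation}\label{eq:jumps}
 [v'_T]=-[n^{-1}]\,\nabla_\Sigma(hD),\qquad
 [n\,v'\cdot\nu]=[n]\dv_\Sigma(hv_T).
\end{equation}
The field \(\curl v_\varepsilon\) is continuous across the interface.
Differentiating this condition in the same way, and using the equation, we also
have
\begin{equation}\label{eq:jumps2}
 [b_T(v')]=\lambda[n]\,hv_T,\qquad \dv v'_\pm=0\quad\text{on }\Sigma .
\end{equation}

Replace the normal derivatives in \eqref{eq:jumps2} by \eqref{eq:dtn}. Then
\eqref{eq:jumps} and \eqref{eq:jumps2} form a pseudodifferential system for the
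boundary values of \(v'_\pm\). Write these values as \((x_\pm,y_\pm)\), split
into tangential and normal parts. The principal symbols of the left-hand sides
are
\begin{gather*}
 x_+-x_-,\qquad n_+y_+-n_-y_-,\\
 -|\xi|(x_++x_-)-i\xi\,(y_+-y_-),\qquad i\xi\cdot x_\pm\mp|\xi|\,y_\pm .
\end{gather*}
This symbol is injective. Indeed, suppose that all these expressions vanish.
The first and last give \(x_\pm=x\) and \(y_\pm=\pm i\xi\cdot x/|\xi|\). The
second then gives \(y_\pm=0\), and the third gives \(x=0\).

Compose the equations \eqref{eq:jumps2} with an elliptic operator of order
\(-1\). The resulting system has order zero and admits a left parametrix. Its
right-hand side is an operator of order one applied to \(h\,e(v)\). Inserting
the solution in \eqref{eq:dotT} and \eqref{eq:dotN} proves
\eqref{eq:response}, with an operator \(\cA\) of order one that does not depend
on \(v\).

By injectivity, the principal symbol of \(\cA\) is determined by any solution
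of the principal system. Let \(f\) and \(g\) stand for \(hv_T\) and \(hD\). The
right-hand side of \eqref{eq:jumps2} is of lower order. The ansatz
\((x_\pm,y_\pm)=\phi_\pm(i\xi,\mp|\xi|)\) annihilates the last two expressions
above, and \eqref{eq:jumps} is satisfied if
\[
 \phi_++\frac g{n_+}=\phi_-+\frac g{n_-}=\phi,\qquad
 \phi=\frac{2g}{n_++n_-}-\kappa\,\frac{i\xi\cdot f}{|\xi|}.
\]
To principal order, \eqref{eq:dotT} and \eqref{eq:dotN} now read
\[
 \dot e_T=\kappa\,\frac{\xi\xi^T}{|\xi|}f+\frac{2i\xi}{n_++n_-}\,g,\qquad
 \dot D=-\frac{2n_+n_-}{n_++n_-}\,i\xi\cdot f-\kappa|\xi|\,g .
\]
Since \(e_N=D/\sqrt{n_+n_-}\), this is \eqref{eq:symbol}.\qed
\end{appendices}

\end{document}
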